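\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsfonts}
\usepackage[margin=1.05in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{construction}[thm]{Construction}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bs}{\backslash}
\newcommand{\cut}{\operatorname{cut}}

\title{Hyperbolic groups that do not split are commensurably co-Hopfian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification.} Primary 20F67; Secondary 20E07; 20F65; 57M10}

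\begin{document}

\begin{abstract}
A group is {\it commensurably co-Hopfian} if none of its finite-index subgroups embeds in it with infinite index. Stark and Woodhouse conjectured that a one-ended hyperbolic group has this property if its JSJ decomposition has no hanging Fuchsian vertex, and fails to have it if the decomposition has no rigid vertex. We prove the second assertion. We prove the first when the decomposition is trivial: every one-ended hyperbolic group that does not split over a two-ended subgroup is commensurably co-Hopfian. We deduce a criterion for abstract commensurability.
\end{abstract}

\maketitle

\section{Introduction}

An infinite-sheeted cover of a closed aspherical manifold has smaller cohomological dimension than the manifold, so it is not homotopy equivalent to any finite-sheeted cover. Strebel \cite{strebel} extended this drop in dimension to all Poincar\'e duality groups. For hyperbolic groups, statements of this kind require other methods. Sela \cite{sela} proved that a torsion-free one-ended hyperbolic group is {\it co-Hopfian}, meaning that it is not isomorphic to a proper subgroup. Lazarovich \cite{lazarovich} proved that isomorphic finite-index subgroups of a non-elementary hyperbolic group have the same index. Neither theorem prevents a finite-index subgroup from reappearing with infinite index.

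\begin{definition}
A group $G$ is {\it commensurably co-Hopfian} if every injective homomorphism from a finite-index subgroup of $G$ to $G$ has finite-index image.
\end{definition}

Non-abelian free groups do not have this property. Whyte asked whether it can fail for a one-ended hyperbolic group; see \cite{bestvina}. Stark and Woodhouse \cite{starkwoodhouse} showed that it fails for every {\it simple surface amalgam}, a union of three or more hyperbolic surfaces, each with one boundary component, along their boundaries.

They proposed that surfaces account for all failures. By Bowditch \cite{bowditch}, a one-ended hyperbolic group that is not virtually a closed surface group has a canonical {\it JSJ decomposition} over two-ended subgroups. Its vertex groups are two-ended, maximal hanging Fuchsian, or rigid. The decomposition is trivial exactly when the group does not split over a two-ended subgroup.

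\begin{conj}[Stark--Woodhouse \cite{starkwoodhouse}] \label{conj}
Let $G$ be a one-ended hyperbolic group that is not virtually a closed surface group.
\begin{enumerate}
\item[(a)] If the JSJ decomposition has no maximal hanging Fuchsian vertex group, then $G$ is commensurably co-Hopfian.
\item[(b)] If the JSJ decomposition has no rigid vertex group, then $G$ is not commensurably co-Hopfian.
\end{enumerate}
\end{conj}

We prove part (b), and we prove part (a) when the decomposition is trivial.

\begin{thm} \label{thm:flexible}
Let $G$ be a one-ended hyperbolic group that is not virtually a closed surface group. If every vertex group in the JSJ decomposition of $G$ is two-ended or maximal hanging Fuchsian, then $G$ is not commensurably co-Hopfian.
\end{thm}

\begin{thm} \label{thm:rigid}
Every one-ended hyperbolic group that does not split over a two-ended subgroup is commensurably co-Hopfian.
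\end{thm}

Theorem~\ref{thm:rigid} covers all infinite hyperbolic groups with property (T), and all hyperbolic groups whose boundary is a Sierpi\'nski carpet or a Menger curve. We know of no earlier result that covers any of these classes. The group may have torsion and need not be residually finite, and the embeddings are not assumed to be quasiconvex.

Theorem~\ref{thm:flexible} is proved in Section~\ref{sec:amalgam} by a construction resembling the one Stark \cite{stark} used to show that quotients of the Davis complex are not topologically rigid. She builds two spaces over the singular set, extends them across the two-dimensional pieces, and matches the results by a homeomorphism of surfaces that ignores how they lie over the base. Her two spaces are finite covers. Here, as in \cite{starkwoodhouse}, one is a finite cover and the other is only immersed. A cut-and-paste with closed surfaces lets us carry this out for an arbitrary amalgam.

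Theorem~\ref{thm:rigid} says that no such rearrangement exists when the boundary has no cut pairs. In Section~\ref{sec:straight} we show that every embedding of a finite-index subgroup is realized by a map whose average Lipschitz constant is bounded independently of the subgroup and the embedding. In Section~\ref{sec:iterate} we show that the iterates of an embedding with infinite-index image cannot all obey this bound.

Our argument does not reach the rest of Conjecture~\ref{conj}(a), because Dehn twists destroy the uniform bound. The following case is left open.

\begin{question}
Suppose the JSJ decomposition of $G$ is non-trivial and has only rigid and two-ended vertex groups. Is $G$ commensurably co-Hopfian?
\end{question}

Theorem~\ref{thm:rigid} also bears on abstract commensurability. Say that $G$ {\it virtually embeds} in $G'$ if a finite-index subgroup of $G$ embeds in $G'$.

\begin{cor} \label{cor}
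Let $G$ be as in Theorem~\ref{thm:rigid}, and let $G'$ be any group. If each of $G$ and $G'$ virtually embeds in the other, then they are abstractly commensurable.
\end{cor}

For example, by Mihalik--Tschantz \cite{mihaliktschantz}, the corollary applies to a hyperbolic right-angled Coxeter group whose defining graph is not complete and is not separated by a clique, possibly empty, or by the suspension of one.

\subsection*{Sources of ideas}
The plan of first bounding embeddings and then iterating is that of Rips--Sela \cite{ripssela} and Sela \cite{sela}, who work with a fixed domain. Counting over a finite cover by means of Mineyev's bicombing \cite{mineyev} is due to Lazarovich \cite{lazarovich}, who builds on Delzant \cite{delzant}. Lemma~\ref{lem:centers} is a form of a lemma of Benjamini--Schramm \cite{benjaminischramm}, which Hutchcroft \cite{hutchcroft} adapted to hyperbolic graphs. Lemma~\ref{lem:anchor} imitates the retraction onto an injective hull \cite{lang}, and Proposition~\ref{prop:estimates}(c) is a finitary version of an argument of Adams \cite{adams}. Our compositions of cocycles are compositions of randomorphisms in the sense of Monod \cite{monod}. The last step of Section~\ref{sec:iterate} is a quantitative form of the stability of Hilbert space \cite{krivinemaurey}.

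\section{Surface amalgams} \label{sec:amalgam}

\begin{lemma} \label{lem:amalgam}
Let $G$ be as in Theorem~\ref{thm:flexible}. A finite-index subgroup of $G$ is the fundamental group of a connected space $\cX$ of the following form. There are compact connected oriented surfaces $S_1, \ldots, S_m$, each of positive genus and with non-empty boundary, and every boundary component is glued homeomorphically to one of finitely many oriented circles. Each circle receives at least two boundary components, and some circle receives at least three.
\end{lemma}

\begin{proof}
The vertex groups are virtually free and quasiconvex, and the edge groups are two-ended. A hyperbolic group with a quasiconvex hierarchy is virtually special \cite{wise}. So $G$ is virtually torsion-free, and its quasiconvex subgroups are separable \cite{haglundwise}.

For each orbit of vertices in the JSJ tree, choose a representative $v$ and a torsion-free finite-index subgroup $G_v' \leq G_v$ as follows. If $G_v$ is two-ended, then $G'_v$ fixes each of the finitely many edges at $v$. If $G_v$ is hanging Fuchsian, then $G'_v$ is the fundamental group of an orientable surface of positive genus. By separability there is a finite-index normal subgroup $G' \leq G$ with $G' \cap G_v \leq G'_v$ for every chosen $v$. The quotient graph of groups for $G'$ is realized by surfaces and circles as described. The tree is minimal, so every circle receives at least two boundary components. If every circle received exactly two, then $\cX$ would be a closed surface.
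\end{proof}

Give each $S_i$ a hyperbolic metric with geodesic boundary components of length one, and glue by isometries. Then $\cX$ is locally CAT$(-1)$.

\begin{construction}[The immersed space $\cX^*$] \label{con:star}
Take two copies of each $S_i$. At a circle receiving the boundary components $b_1, \ldots, b_k$, glue the first copy of $b_l$ to the second copy of $b_{l+1}$, with indices modulo $k$. Since $k \geq 2$, the result is a closed surface with a local isometry to $\cX$. Let $F_i$ be a component of its orientation double cover. We choose it to contain a copy of the interior of $S_i$.

Each $\chi(F_i)$ is even and negative. Choose an integer $n>1$ such that $n-1$ is divisible by every $\chi(F_i)$. Then $n$ is odd, and
\[ m_i = (n-1)\chi(S_i)/\chi(F_i) \]
is a positive integer. Let $a_i$ be a non-separating simple closed geodesic in the interior of $S_i$. A surjection $H_1(F_i) \to \Z$ killing the copy of $a_i$ defines a connected cyclic cover $F_i' \to F_i$ of degree $m_i$ to which $a_i$ lifts.

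Cut $S_i$ along $a_i$, cut $F'_i$ along one lift of $a_i$, and glue the left side of each cut to the right side of the other. The resulting surface $S_i^*$ is connected, because $a_i$ does not separate $S_i$. The orientation of $S_i$ extends over it, and
\[ \partial S_i^* = \partial S_i, \qquad \chi(S_i^*) = \chi(S_i) + m_i \chi(F_i) = n\chi(S_i). \]
Let $\cX^*$ be obtained from $\cX$ by replacing each $S_i$ with $S_i^*$. The maps of the pieces assemble to a local isometry $\cX^* \to \cX$.
\end{construction}

We use the following lemma of W.~Neumann \cite[Lemma 3.2]{wneumann}. Let $S$ be a compact connected oriented surface of positive genus, and prescribe a partition of $n$ for each boundary component. Then $S$ has a connected $n$-sheeted cover with these boundary degrees if and only if the total number of parts has the parity of $n\chi(S)$.

\begin{proof}[Proof of Theorem~\ref{thm:flexible}]
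Cover each circle of $\cX$ by a single circle, with degree $n$. The number of boundary components of $S_i$ has the parity of $\chi(S_i)$, and $n$ is odd. By Neumann's lemma, $S_i$ has a connected $n$-sheeted cover $S'_i$ in which every boundary component has connected preimage. So the cover of the circles extends to a connected $n$-sheeted cover $\cX' \to \cX$.

Choose an orientation-preserving homeomorphism from each circle of $\cX'$ to the circle it covers. These induce an orientation-preserving homeomorphism $\partial S_i' \to \partial S_i = \partial S_i^*$. The connected oriented surfaces $S'_i$ and $S_i^*$ have the same Euler characteristic, so this homeomorphism extends to one from $S_i'$ to $S_i^*$. Thus $\cX'$ and $\cX^*$ are homeomorphic.

The local isometry $\cX^* \to \cX$ is $\pi_1$-injective and lifts to an isometric embedding of universal covers \cite[II.4.14]{bridsonhaefliger}. Suppose $S_i$ meets a circle that receives at least three boundary components. The interior of $S_i^*$ contains a curve over that circle, and only two sheets of $\cX^*$ meet along this curve. So the convex image of $\widetilde{\cX^*}$ misses a whole component of the complement of a line in $\widetilde{\cX}$. That component contains points arbitrarily far from the image. Hence $\pi_1(\cX^*) \cong \pi_1(\cX')$ has infinite index in $\pi_1(\cX)$.
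\end{proof}

\section{Virtual embeddings can be straightened.} \label{sec:straight}

In this section, $G$ is a one-ended hyperbolic group that is not virtually a closed surface group and does not split over a two-ended subgroup. Then $\partial G$ is connected and locally connected \cite{bestvinamess, swarup}, and it has no local cut points \cite{bowditch}. Consequently, the complement of any finite subset of $\partial G$ is path connected.

Fix a finite symmetric generating set $\cS$, with Cayley graph $\G$ and word metric $d$. Write $|g| = d(1,g)$ and $B_r = \{g : |g| \leq r\}$. The Gromov product at $x$ is written $(\cdot|\cdot)_x$, and the subscript is omitted when $x=1$. Fix an integer $\delta \geq 1$ that serves for the four-point condition, for thin triangles, and for the synchronous fellow-traveling of asymptotic rays with adjacent initial points. The letter $C$ and the symbol $O(\cdot)$ stand for constants depending only on $G$ and $\cS$. Symmetric difference is written $\oplus$.

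\subsection{Cuts}

A vertex $x$ is an {\it $R$-center} of a set $S \subset G$ if there are $s_1,s_2,s_3 \in S$ with $(s_i|s_j)_x \leq R$ for all $i \neq j$. The $s_i$ need not be distinct, so every vertex within $R$ of $S$ is an $R$-center.

\begin{lemma} \label{lem:centers}
For each $R$ there is $C_R$ such that every finite set $S \subset G$ has at most $C_R|S|$ $R$-centers.
\end{lemma}

\begin{proof}
Fix a spanning tree of $\G$ containing a geodesic $\gamma_s$ from $1$ to each vertex $s$. Put $o(s,s') = \gamma_s(\lfloor (s|s') \rfloor)$. By tree approximation for $1,x,s_1,s_2,s_3$, an $R$-center $x$ lies within $R + O(1)$ of some $o(s_i,s_j)$. It is therefore enough to find $O(|S|)$ vertices such that each $o(s,s')$ with $s,s' \in S$ lies within $O(1)$ of one of them.

Order $S$. For $a \in S$, let $\sigma_a$ be the set of vertices of $\gamma_a$ that lie on no earlier geodesic. The sets $\sigma_a$ are disjoint terminal segments. If $\sigma_a$ is non-empty, let $p_a$ be its first vertex. Call $(a,a')$ {\it close} if $\sigma_{a'}$ comes within $\delta$ of $p_a$. There are $O(|S|)$ close pairs. We take the points of $S$, the points $p_a$, and the points $o(a,a')$ for close pairs.

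Given $s,s' \in S$, let $t = \lfloor (s|s') \rfloor$ and $t' = t + 2\delta+2$. If $|s|$ or $|s'|$ is less than $t'$, then $o(s,s')$ is within $O(1)$ of $s$ or $s'$. Otherwise, let $\gamma_s(t') \in \sigma_a$ and $\gamma_{s'}(t') \in \sigma_{a'}$. If $|p_a|$ or $|p_{a'}|$ exceeds $t$, then $o(s,s')$ is within $O(1)$ of $p_a$ or $p_{a'}$. In the remaining case we may assume by symmetry that $|p_{a'}| \leq |p_a| \leq t$. The vertex $\gamma_{s'}(|p_a|)$ lies in $\sigma_{a'}$ and is within $\delta$ of $p_a$, so $(a,a')$ is close. Since $(a|s) \geq t'$ and $(a'|s') \geq t'$, the four-point condition gives $t - 2\delta \leq (a|a') < t'$. So $o(a,a')$ is within $O(1)$ of $o(s,s')$.
\end{proof}

For $b \subset G$, let $\cut(b)$ be the set of edges with exactly one endpoint in $b$. Now let $c$ be a finite set of edges. For a path $\gamma$, let $c(\gamma) \in \Z/2\Z$ be the parity of the number of times $\gamma$ traverses an edge of $c$. The {\it defect} $S(c)$ is the finite set of vertices lying on a loop $\gamma$ of length at most $2\delta+2$ with $c(\gamma)=1$.

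Fix geodesic rays $\rho_1, \ldots, \rho_5$ from $1$ with distinct endpoints $\xi_1, \ldots, \xi_5$, and define
\[ b(c) = \{ x \in G : c(x\rho_l) = 1 \text{ for at least three values of } l \}. \]
Then $b(gc) = g\,b(c)$ for $g \in G$. If $x$ is far from $c$, at most one of the diverging rays $x\rho_l$ meets $c$. So $b(c)$ is finite. The next lemma is the only place where the absence of local cut points is used.

\begin{lemma} \label{lem:cut}
Every finite set $c$ of edges satisfies $|c \oplus \cut(b(c))| \leq C|S(c)|$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:centers}, it suffices to find $R$ such that both endpoints of every edge in $c \oplus \cut(b(c))$ are $R$-centers of $S(c)$. Suppose there is no such $R$. After translating and passing to a subsequence, we have a generator $s$ and sets $c_n$ such that the edge $e = \{1,s\}$ lies in $c_n \oplus \cut(b(c_n))$, while $1$ is not an $n$-center of $S(c_n)$.

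We may assume that $S(c_n)$ converges in the Hausdorff topology to a closed, possibly empty, set $\Lambda \subset G \cup \partial G$. Since $S(c_n)$ misses $B_n$, we have $\Lambda \subset \partial G$. Three distinct points of $\Lambda$ would make $1$ an $n$-center for large $n$, so $|\Lambda| \leq 2$. Choose a continuum $K \subset \partial G \setminus \Lambda$ containing every point $\xi_l$ or $s\xi_l$ that is not in $\Lambda$. The union of $K$ with all geodesic rays from $1$ to $K$ is compact and disjoint from $\Lambda$. Fix $n$ so large that it is disjoint from $S(c_n)$.

Let $\gamma$ be a ray from $1$ to $\xi \in K$. Let $\gamma'$ be a ray from $1$ or $s$ that stays $\delta$-close to $\gamma$ until both have permanently left the $\delta$-neighborhood of $c_n$. The ladder between them consists of loops of length at most $2\delta+2$ through vertices of $\gamma$, and $c_n$ vanishes on each of these loops. Hence $c_n(\gamma') = c_n(\gamma)$ if $\gamma'$ starts at $1$, and $c_n(\gamma') = c_n(\gamma) + c_n(e)$ if it starts at $s$.

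It follows that $c_n(\gamma)$ depends only on $\xi$ and is locally constant on $K$. So it takes a single value $\epsilon$ on all rays from $1$ to $K$, and the value $\epsilon + c_n(e)$ on all rays from $s$ to $K$. At least three of the $\xi_l$, and at least three of the $s\xi_l$, lie in $K$. Therefore $e \in \cut(b(c_n))$ if and only if $e \in c_n$, a contradiction.
\end{proof}

\subsection{Geodesics modulo two}

Mineyev \cite[Theorem 10]{mineyev} constructs a constant $T$ and, for all $a,a' \in G$, a finitely supported real $1$-chain $\kappa(a,a')$ in $\G$ with boundary $a'-a$. The map $\kappa$ is $G$-equivariant and antisymmetric. The chain $\kappa(a,a')$ is supported within $T$ of every geodesic $[a,a']$, and
\[ \|\kappa(a,a')\|_1 \leq T\, d(a,a'), \qquad \|\kappa(a,a') + \kappa(a',a'') + \kappa(a'',a)\|_1 \leq T. \]
The coefficients of these chains are uniformly bounded. To see this, take an edge within $T$ of a vertex $o \in [a,a']$, and let $[a_1,a_2]$ be the part of $[a,a']$ within $2T+2$ of $o$. The chains $\kappa(a,a_1)$ and $\kappa(a_2,a')$ vanish on the edge, so its coefficient in $\kappa(a,a')$ is at most $2T + \|\kappa(a_1,a_2)\|_1$ in absolute value.

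Let $\Omega = G \times (0,\infty)$, and let $\mu$ be the product of counting measure and Lebesgue measure. The group $G$ acts on the first factor. Define
\[ w_{aa'}(v) = \sum_{e \ni v} |\kappa(a,a')(e)|, \qquad W(a,a') = \{(v,t) \in \Omega : t < w_{aa'}(v)\}, \qquad D(a,a') = \mu W(a,a'). \]
The sets $W(a,a')$ are symmetric and equivariant, and $W(a,a) = \emptyset$.

\begin{lemma} \label{lem:walls}
The following hold for all $a,a',a'' \in G$.
\begin{enumerate}
\item[(a)] $d(a,a') \leq D(a,a') \leq C\, d(a,a')$.
\item[(b)] $\mu\big(W(a,a') \oplus W(a',a'') \oplus W(a'',a)\big) \leq C$.
\item[(c)] If $o$ is within $\delta$ of a geodesic $[a,a']$, then $D(a,a') \geq D(a,o) + D(o,a') - C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $D(a,a') = 2\|\kappa(a,a')\|_1$, and a chain with boundary $a'-a$ has norm at least $d(a,a')$. This gives (a).

For (b), only $O(1)$ vertices $v$ are within $T+1$ of all three sides of the triangle, and each contributes $O(1)$. At any other vertex, one of the three chains vanishes on all incident edges, say $\kappa(a',a'')$. The contribution of $v$ is then
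\[ |w_{aa'}(v) - w_{a''a}(v)| \leq \sum_{e \ni v} \big|\big(\kappa(a,a') + \kappa(a',a'') + \kappa(a'',a)\big)(e)\big|, \]
and these terms sum to at most $2T$.

In (c), the set $W(a,o) \cap W(o,a')$ lies over vertices within $O(1)$ of $o$, so it has bounded measure. Now apply (b).
\end{proof}

We will move a point $a$ across a set $Y \subset \Omega$ of finite measure, and then return to $G$. For such a pair $(a,Y)$, define
\[ h(p) = \sup_{v \in G} \Big( D(p,v) - \mu\big(W(v,a) \oplus Y\big) \Big), \qquad p \in G. \]
By Lemma~\ref{lem:walls}(b) we have $h(p) \leq D(p,a) + \mu(Y) + C$, and taking $v=a$ shows $h \geq -\mu(Y)$. A vertex $p$ with $h(p) \leq \inf h + 1$ is an {\it anchor} of $(a,Y)$. This notion is $G$-equivariant.

\begin{lemma} \label{lem:anchor}
If $p$ and $p'$ are anchors of $(a,Y)$ and $(a',Y')$, then
\[ d(p,p') \leq C + 4\,\mu\big(W(a,a') \oplus Y \oplus Y'\big). \]
\end{lemma}

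\begin{proof}
By Lemma~\ref{lem:walls}(b), the functions $h$ and $h'$ of the two pairs differ by at most $r = \mu(W(a,a') \oplus Y \oplus Y') + C$. So $h(p)$ and $h(p')$ are at most $\inf h + 1 + 2r$. Let $o$ be a vertex nearest the midpoint of $[p,p']$. For every $v$, the vertex $o$ is within $\delta$ of $[p,v]$ or of $[p',v]$. Parts (a) and (c) of Lemma~\ref{lem:walls} give
\[ D(o,v) \leq \max\{D(p,v), D(p',v)\} - \tfrac12 d(p,p') + C. \]
Hence $\inf h \leq h(o) \leq \inf h + 1 + 2r - \frac12 d(p,p') + C$.
\end{proof}

\subsection{The uniform estimates}

Let $H \leq G$ have finite index, and let $\psi \colon H \to G$ be an injective homomorphism. A map $f \colon G \to G$ is {\it $\psi$-equivariant} if $f(hx) = \psi(h)f(x)$ for all $h \in H$. Such a map may be chosen freely on coset representatives. It is Lipschitz, and it is finite-to-one because $\psi$ is injective. Let $\E$ and $\PP$ refer to a uniformly random coset $Hx$, and set
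\[ \|f\| = \sum_{s \in \cS} \E\, d(f(x), f(xs)). \]
If a measurable function $\Phi \geq 0$ on $G \times \Omega$ satisfies $\Phi(hx,\psi(h)\omega) = \Phi(x,\omega)$, then integrating over $H \bs (G \times \Omega)$ in two ways gives
\begin{equation} \label{eq:transport}
[G:H]\; \E \int_\Omega \Phi(x,\omega)\, d\mu = \int_{\psi(H)\bs \Omega}\ \sum_{x \in G} \Phi(x,\omega)\, d\mu .
\end{equation}
The same identity holds with $G$ in place of $\Omega$.

\begin{prop} \label{prop:estimates}
There are constants $C_0 \geq |\cS|$ and $M$ such that the following hold for all $H$ and $\psi$.
\begin{enumerate}
\item[(a)] Some $\psi$-equivariant map $f$ has $\|f\| \leq C_0$.
\item[(b)] Any two $\psi$-equivariant maps satisfy $\E\, d(f(x),f'(x)) \leq C(1+\|f\|+\|f'\|)$.
\item[(c)] If $f$ is $\psi$-equivariant and $\|f\| \leq C_0$, then $\PP\big(|f^{-1}(f(x))| > M\big) \leq 1/10$.
\end{enumerate}
\end{prop}

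\begin{proof}
(a) Start with any $\psi$-equivariant map $f_0$. For $\omega \in \Omega$, let $c_\omega$ be the set of edges $\{x,y\}$ with $\omega \in W(f_0(x),f_0(y))$. If $\omega = (v,t)$, then $f_0$ sends each such edge to within a bounded distance of $v$, where the bound depends on $f_0$. So for fixed $v$, all the sets $c_\omega$ lie in one finite set of edges. They are empty when $t$ is large, and when $v$ is outside finitely many $\psi(H)$-orbits. By \eqref{eq:transport}, the sets
\[ Y(x) = \{\omega \in \Omega : x \in b(c_\omega)\} \]
have finite measure. They satisfy $Y(hx) = \psi(h)Y(x)$, so we can choose an anchor $f(x)$ of $(f_0(x),Y(x))$ in a $\psi$-equivariant way.

For an edge $\{x,y\}$, the set $W(f_0(x),f_0(y)) \oplus Y(x) \oplus Y(y)$ consists of those $\omega$ for which the edge lies in $c_\omega \oplus \cut(b(c_\omega))$. Lemma~\ref{lem:anchor}, identity \eqref{eq:transport} and Lemma~\ref{lem:cut} give
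\begin{align*}
\|f\| &\leq C + \frac{C}{[G:H]} \int_{\psi(H)\bs\Omega} |c_\omega \oplus \cut(b(c_\omega))|\, d\mu \\
&\leq C + \frac{C}{[G:H]} \int_{\psi(H)\bs\Omega} |S(c_\omega)|\, d\mu \ = \ C + C\, \E\, \mu\{\omega : x \in S(c_\omega)\}.
\end{align*}
There are $O(1)$ loops $\gamma$ of length at most $2\delta+2$ through $x$. Triangulating such a loop from $x$ and applying Lemma~\ref{lem:walls}(b) shows that $\mu\{\omega : c_\omega(\gamma)=1\} = O(1)$. So $\|f\|$ is bounded independently of $H$, $\psi$ and $f_0$.

(b) The sets $b_\omega = \{x : \omega \in W(f(x),f'(x))\}$ are finite, because $d(f(x),f'(x))$ is bounded and $f$ is finite-to-one. Since $G$ is not amenable, $|b_\omega| \leq C|\cut(b_\omega)|$. By Lemma~\ref{lem:walls}(b), the set of $\omega$ for which a given edge $\{x,y\}$ lies in $\cut(b_\omega)$ has measure at most $D(f(x),f(y)) + D(f'(x),f'(y)) + C$. Integrate using \eqref{eq:transport}, and apply Lemma~\ref{lem:walls}(a).

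(c) Let $k = 41$. Choose loxodromic elements $g_1, \ldots, g_k$ and open sets $U_1^\pm, \ldots, U_k^\pm \subset G \cup \partial G$ with pairwise disjoint closures such that $g_i(G \setminus U_i^-) \subset U_i^+$. There is $R$ bounding the Gromov product of any two vertices that lie in different sets $U_i^+$. Let $r = kC_0 \max |g_i|$, and let $m$ be an integer with $m \geq 4kC_R|B_r|$.

Call $x$ a {\it heavy center} of a finite set $S$ if $|S \cap xU_i^+| \geq m$ for three values of $i$. Keep each point of $S$ independently with probability $1/m$. A heavy center is then an $R$-center of the retained set with probability at least $(1-1/e)^3 > 1/4$. By Lemma~\ref{lem:centers}, $S$ has at most $4C_R|S|/m$ heavy centers.

Put $F(x) = x^{-1}f^{-1}(f(x))$, which depends only on $Hx$, and let $\eta = \PP(|F(x)| \geq 2m)$. Let $E_i$ be the event that
\[ |F(xg_i) \setminus U_i^-| \geq m \qquad \text{and} \qquad d(f(x),f(xg_i)) \leq r. \]
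A set with at least $2m$ points has at least $m$ points outside $U_i^-$ for all but at most one $i$. The coset $Hxg_i$ is uniform, and $\E\, d(f(x),f(xg_i)) \leq C_0|g_i| \leq r/k$. By Markov's inequality,
\[ \textstyle\sum_i \PP(E_i) \geq (k-1)\eta - 1. \]

For $q \in G$, let $S_q = f^{-1}(qB_r)$. On the event $E_i$, the set $S_{f(x)}$ contains $xg_iF(xg_i)$, so it has at least $m$ points in $xU_i^+$. If three of the events occur, then $x$ is a heavy center of $S_{f(x)}$. By \eqref{eq:transport}, this has probability at most
\[ \frac{1}{[G:H]} \sum_{q \in \psi(H) \bs G} \frac{4C_R|S_q|}{m} = \frac{4C_R|B_r|}{m} \leq \frac1k. \]
Thus $\sum_i \PP(E_i) \leq 3$, and $\eta \leq 4/(k-1) = 1/10$. Take $M = 2m$.
\end{proof}

\section{A group that does not split is commensurably co-Hopfian.} \label{sec:iterate}

To control the composite of two straightened maps, we insert a random translation between them. Cocycles keep track of this. From now on, every finite set carries the uniform probability measure.

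Let $Z$ be a finite right $G$-set. A {\it cocycle} is a map $\alpha \colon Z \times G \to G$ with $\alpha(z,gg') = \alpha(z,g)\alpha(zg,g')$. It is {\it faithful} if $\alpha(z,g) \neq 1$ whenever $g \neq 1$ fixes $z$. A {\it gauge} is a function $u \colon Z \to G$. We write
\[ \alpha^u(z,g) = u(z)^{-1}\alpha(z,g)u(zg), \qquad \|u\| = \sum_{s \in \cS} \E|\alpha^u(z,s)|, \qquad m_u(z) = |\{g : \alpha^u(z,g) = 1\}|. \]
The cocycle identity gives $\E|\alpha^u(z,g)| \leq \|u\|\,|g|$.

If $\alpha$ is faithful, then $\alpha(z,\cdot)$ restricts to an injective homomorphism $\psi$ on the stabilizer of $z$. Gauges on the orbit of $z$ correspond to $\psi$-equivariant maps by $f(g) = \alpha(z,g)u(zg)$. So Proposition~\ref{prop:estimates} applies orbit by orbit.

Let $Q(\alpha)$ be the quotient of $Z \times G$ by the action $(z,q) \mapsto (zg, \alpha(z,g)^{-1}q)$, and write $[z,q]$ for the class of $(z,q)$. The group $G$ acts on $Q(\alpha)$ by $[z,q]g = [z,qg]$. A gauge defines a map $\bar u \colon Z \to Q(\alpha)$ by $\bar u(z) = [z,u(z)]$. The fiber of $\bar u$ through $z$ has at most $m_u(z)$ points, and
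\begin{equation} \label{eq:bar}
[z, \alpha(z,g)u(zg)] = \bar u(zg).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
An infinite-index subgroup of a virtual surface group is virtually free, so such groups are commensurably co-Hopfian. We may therefore assume that $G$ is as in Section~\ref{sec:straight}. Suppose $H \leq G$ has finite index and $\psi \colon H \to G$ is injective with infinite-index image. Let $Z = H \bs G$, choose a $\psi$-equivariant map $f$ with $f(1)=1$, and put $\alpha(Hx,g) = f(x)^{-1}f(xg)$. This cocycle is faithful, and $Q(\alpha) \cong \psi(H) \bs G$ is a single infinite orbit.

\medskip \noindent {\it Step 1: Iterates.}
Let $Z_n = Z^n$, let $\alpha_0(\cdot,g) = g$, and let $\alpha_1 = \alpha$. There are actions on the sets $Z_n$, and cocycles $\alpha_n$, such that for $(z',z'') \in Z_j \times Z_k$,
\[ (z',z'')g = (z'\alpha_k(z'',g),\, z''g), \qquad \alpha_{j+k}((z',z''),g) = \alpha_j(z',\alpha_k(z'',g)). \]
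Indeed, take $j=1$ as a recursive definition; the other cases follow by induction. Each $\alpha_n$ is faithful. Write $Q_n = Q(\alpha_n)$, and write $z^{(j)}$ for the first $j$ coordinates of $z$. For $j \leq n$, the formula $[z,q] \mapsto [z^{(j)},q]$ defines a $G$-equivariant map $Q_n \to Q_j$.

By Proposition~\ref{prop:estimates}(a), choose a gauge $u_n$ for $\alpha_n$ that has norm at most $C_0$ on each orbit, with $u_0=1$. Put $\beta_n = \alpha_n^{u_n}$ and $m_n = m_{u_n}$. By part (c) of the proposition, $\PP(m_n > M) \leq 1/10$.

For $1 \leq j \leq n$ and $z = (z',z'') \in Z_j \times Z_{n-j}$, define
\[ y_j(z) = z'u_{n-j}(z'') \in Z_j, \qquad p_j(z) = \alpha_j(z',u_{n-j}(z''))\, u_j(y_j(z)) \in G. \]
The point $y_j(z)$ is uniform in $Z_j$ and independent of $z''$. Viewing $p_j$ as a gauge for $\alpha_n$, the cocycle identity gives
\[ \alpha_n^{p_j}(z,g) = \beta_j\big(y_j(z), \beta_{n-j}(z'',g)\big). \]
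By independence, $\|p_j\| \leq C_0^2$. Proposition~\ref{prop:estimates}(b) now provides a constant $C_1$, independent of $j$ and $n$, such that $\E\, d(p_j,u_n) \leq C_1$. Let $r = 10C_1$. Using Markov's inequality and \eqref{eq:bar}, we have
\begin{equation} \label{eq:near}
\PP\big(d(p_j(z),u_n(z)) > r\big) \leq 1/10, \qquad [z^{(j)},p_j(z)] = \bar u_j(y_j(z)).
\end{equation}

\medskip \noindent {\it Step 2: Test points.}
Let $\Sigma = \bar u_1(Z)B_r$, a finite subset of the infinite orbit $Q_1$. Fix an integer $t \geq 10M^2|B_r|^2$. A group is not a finite union of cosets of infinite-index subgroups \cite{bneumann}. So there are $g_1, \ldots, g_t \in G$ for which the sets $\Sigma g_l$ are pairwise disjoint. This is the only use of the assumption that $\psi(H)$ has infinite index.

Fix $n = 2^N$. Choose $z \in Z_n$ and $g \in \{g_1, \ldots, g_t\}$ uniformly and independently. For $1 \leq i \leq n$, write $z = (z',w) \in Z_i \times Z_{n-i}$, and put
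\[ x = u_{n-i}(w)g, \qquad y = z'x, \qquad P_i = \alpha_i(z',x)\,u_i(y). \]
The point $y$ is uniform in $Z_i$ and independent of $(w,g)$. For $1 \leq j \leq n$, put
\[ A_j = \{ q \in G : [z^{(j)},q] \in \bar u_j(Z_j)B_r \}. \]
Thus $A_j$ is a neighborhood of the straightened image of the $j$-th iterate, and $P_i$ is a point in the straightened image of the $i$-th iterate. We claim that
\begin{equation} \label{eq:order}
\PP(P_i \in A_j) \geq 9/10 \ \text{ if } j \leq i, \qquad \PP(P_i \in A_j) \leq 1/2 \ \text{ if } i<j.
\end{equation}

Suppose $j \leq i$. By \eqref{eq:bar} we have $[z',P_i] = [y,u_i(y)]$ in $Q_i$, so $[z^{(j)},P_i] = [y^{(j)},u_i(y)]$ in $Q_j$. Applying \eqref{eq:near} to $y \in Z_i$ proves the first inequality.

\medskip \noindent {\it Step 3: The second inequality.}
Suppose $j = i+k$ with $k \geq 1$. Let $z'' = w^{(k)}$, and let $\rho = [z'',u_{n-i}(w)] \in Q_k$. Call $w$ {\it good} if
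\[ m_k(y_k(w)) \leq M, \qquad d(p_k(w),u_{n-i}(w)) \leq r, \qquad d(p_1(w),u_{n-i}(w)) \leq r. \]
This fails with probability at most $3/10$. If $w$ is good, then by \eqref{eq:near} the point $\rho$ lies in $\bar u_k(y_k(w))B_r$, and its image in $Q_1$ lies in $\Sigma$.

Fix $\sigma \in Q_k$. At most $M|B_r|$ points of $Z_k$ have $m_k \leq M$ and are sent into $\sigma B_r$ by $\bar u_k$. So $\PP(w \text{ is good and } \rho = \sigma) \leq M|B_r|/|Z_k|$, and this probability is zero unless $\sigma$ maps into $\Sigma$. The point $\sigma g_l^{-1}$ maps into $\Sigma$ for at most one $l$. By the independence of $y$, it follows that for each $(y_0,\sigma) \in Z_i \times Q_k$,
\begin{equation} \label{eq:atom}
\PP\big(w \text{ is good and } (y,\rho g) = (y_0,\sigma)\big) \leq \frac{M|B_r|}{t\,|Z_i|\,|Z_k|} = \frac{M|B_r|}{t\,|Z_j|}.
\end{equation}

Now treat $z' \in Z_i$, $z'' \in Z_k$ and $x \in G$ as free variables, and consider the self-map
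\[ ((z',z''),x) \longmapsto \big((z',z''),\ \alpha_i(z',x)u_i(z'x)\big) \]
of $Z_j \times G$. Its fiber through $((z',z''),x)$ has $m_i(z'x)$ points. Let $h \in G$ act on the domain by $((z',z''),x) \mapsto ((z',z'')h, \alpha_k(z'',h)^{-1}x)$. The orbit space of this action is $Z_i \times Q_k$, with quotient map $((z',z''),x) \mapsto (z'x,[z'',x])$. The self-map intertwines this action with the one defining $Q_j$. It therefore descends to a map
\[ \Theta \colon Z_i \times Q_k \to Q_j, \]
whose fiber through $(y_0,\sigma)$ has at most $m_i(y_0)$ points.

Returning to our random variables, $\Theta(y,\rho g) = [z^{(j)},P_i]$. The set $\bar u_j(Z_j)B_r$ has at most $|Z_j||B_r|$ points. So its preimage under $\Theta$ contains at most $M|Z_j||B_r|$ pairs $(y_0,\sigma)$ with $m_i(y_0) \leq M$. Together with \eqref{eq:atom}, this gives
\[ \PP(P_i \in A_j) \leq \frac{3}{10} + \frac{1}{10} + \frac{M^2|B_r|^2}{t} \leq \frac12, \]
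which completes the proof of \eqref{eq:order}.

\medskip \noindent {\it Step 4: The contradiction.}
We have $P_i = p_i(z)\beta_i(y_i(z),g)$. So $\E\, d(P_i,u_n(z)) \leq C_1 + C_0\max|g_l|$. Let $R$ be ten times this bound, and note that $R$ does not depend on $n$. Then $\PP(d(P_i,u_n(z)) > R) \leq 1/10$.

Consider the Hilbert space $L^2(Z_n \times B_R)$, with the probability measure on $Z_n$ and counting measure on $B_R$. Let $a_i(z,q)$ be the probability, given $z$, that $P_i = u_n(z)q$. Let $v_j(z,q)$ be $1$ if $u_n(z)q \in A_j$, and $0$ otherwise. Then $\|a_i\| \leq 1$ and $\|v_j\|^2 \leq |B_R|$. The inner product $\langle a_i,v_j \rangle$ is the probability that $P_i \in A_j$ and $d(P_i,u_n(z)) \leq R$. By \eqref{eq:order},
\[ \langle a_i,v_j \rangle \geq 8/10 \ \text{ if } j \leq i, \qquad \langle a_i,v_j \rangle \leq 1/2 \ \text{ if } i<j. \]

For a dyadic interval $I \subset \{1, \ldots, 2^N\}$, let $a_I$ be the average of the $a_i$ with $i \in I$. Suppose $I$ has left half $I^-$ and right half $I^+$, and let $j$ be the first index of $I^+$. Then $\langle a_{I^+} - a_{I^-}, v_j \rangle \geq 3/10$, so $\|a_{I^+} - a_{I^-}\|^2 \geq 9/(100|B_R|)$. By the parallelogram law,
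\[ \frac{\|a_{I^-}\|^2 + \|a_{I^+}\|^2}{2} \geq \|a_I\|^2 + \frac{9}{400|B_R|}. \]
So the mean of $\|a_I\|^2$ over the intervals of a given length increases by at least $9/(400|B_R|)$ at each of the $N$ halvings. This mean never exceeds $1$, and hence $N \leq 400|B_R|/9$. Since $N$ was arbitrary, we have a contradiction.
\end{proof}

\subsection{Abstract commensurability}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\varphi \colon H \to G'$ and $\varphi' \colon H' \to G$ be embeddings of finite-index subgroups $H \leq G$ and $H' \leq G'$. The composite $\varphi'\varphi$ is defined and injective on the finite-index subgroup $\varphi^{-1}(H')$ of $G$. By Theorem~\ref{thm:rigid}, its image has finite index in $G$. That image lies in $\varphi'(H')$, so $\varphi'$ is an isomorphism from $H'$ to a finite-index subgroup of $G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adams} S. Adams, {\it Indecomposability of equivalence relations generated by word hyperbolic groups}, Topology 33 (1994).

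\bibitem{benjaminischramm} I. Benjamini and O. Schramm, {\it Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. 6 (2001).

\bibitem{bestvina} M. Bestvina, {\it Questions in geometric group theory}, problem list, updated 2004.

\bibitem{bestvinamess} M. Bestvina and G. Mess, {\it The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

\bibitem{bowditch} B. Bowditch, {\it Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem{bridsonhaefliger} M. Bridson and A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{delzant} T. Delzant, {\it L'image d'un groupe dans un groupe hyperbolique}, Comment. Math. Helv. 70 (1995).

\bibitem{haglundwise} F. Haglund and D. Wise, {\it Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem{hutchcroft} T. Hutchcroft, {\it Percolation on hyperbolic graphs}, Geom. Funct. Anal. 29 (2019).

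\bibitem{krivinemaurey} J.-L. Krivine and B. Maurey, {\it Espaces de Banach stables}, Israel J. Math. 39 (1981).

\bibitem{lang} U. Lang, {\it Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. 5 (2013).

\bibitem{lazarovich} N. Lazarovich, {\it Finite index rigidity of hyperbolic groups}, preprint, 2023.

\bibitem{mihaliktschantz} M. Mihalik and S. Tschantz, {\it Visual decompositions of Coxeter groups}, Groups Geom. Dyn. 3 (2009).

\bibitem{mineyev} I. Mineyev, {\it Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).

\bibitem{monod} N. Monod, {\it An invitation to bounded cohomology}, Proceedings of the International Congress of Mathematicians, Madrid, 2006.

\bibitem{bneumann} B. H. Neumann, {\it Groups covered by permutable subsets}, J. London Math. Soc. 29 (1954).

\bibitem{wneumann} W. Neumann, {\it Immersed and virtually embedded $\pi_1$-injective surfaces in graph-manifolds}, Algebr. Geom. Topol. 1 (2001).

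\bibitem{ripssela} E. Rips and Z. Sela, {\it Structure and rigidity in hyperbolic groups I}, Geom. Funct. Anal. 4 (1994).

\bibitem{sela} Z. Sela, {\it Structure and rigidity in (Gromov) hyperbolic groups and discrete groups in rank 1 Lie groups II}, Geom. Funct. Anal. 7 (1997).

\bibitem{stark} E. Stark, {\it Topological rigidity fails for quotients of the Davis complex}, Proc. Amer. Math. Soc. 146 (2018); arXiv:1610.08699.

\bibitem{starkwoodhouse} E. Stark and D. Woodhouse, {\it Hyperbolic groups that are not commensurably co-Hopfian}, Int. Math. Res. Not. IMRN (2021).

\bibitem{strebel} R. Strebel, {\it A remark on subgroups of infinite index in Poincar\'e duality groups}, Comment. Math. Helv. 52 (1977).

\bibitem{swarup} G. A. Swarup, {\it On the cut point conjecture}, Electron. Res. Announc. Amer. Math. Soc. 2 (1996).

\bibitem{wise} D. Wise, {\it The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

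\end{thebibliography}

\end{document}
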